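\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand*{\C}{\mathbb C}
\newcommand*{\R}{\mathbb R}
\newcommand*{\T}{\mathbb T}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\F}{\mathbb F}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\Rm}{\mathcal R}
\newcommand*{\Id}{\mathrm{id}}
\newcommand*{\vtimes}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

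\title{Isocategorical locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine when two second countable locally compact groups have
  unitarily equivalent tensor categories of unitary representations.
  The equivalence need not respect the symmetry or the forgetful
  functor.  It exists if and only if one group is a twist of the other
  by an invariant alternating bicharacter on the dual of a closed
  abelian normal subgroup.  We then show that such twists never change
  a connected group.  So every connected second countable locally
  compact group, and in particular every connected Lie group, is
  determined by its tensor category of representations alone.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Tatsuuma's Duality Theorem~\cite{Tatsuuma} reconstructs a locally
compact group from its unitary representations, their tensor products
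and their underlying Hilbert spaces.  How much of the group is left if
only the abstract tensor category is given?  Following Etingof and
Gelaki~\cite{EG:Isocategorical}, we call two groups
\emph{isocategorical} if these tensor categories are equivalent, where
the symmetry is disregarded as well.  We describe all second countable
locally compact groups that are isocategorical to a given one.  Our
main result is that a connected group is isocategorical only to
itself.

For finite groups, the question was answered by Etingof and
Gelaki~\cite{EG:Isocategorical}, Davydov~\cite{Davydov:Galois}, and
Izumi and Kosaki~\cite{Izumi-Kosaki}.  Isocategorical finite groups
need not be isomorphic.  They differ by an extension class that comes
from a bicharacter on the dual of an abelian normal subgroup.
Neshveyev and Tuset~\cite{Neshveyev-Tuset} extended this description
to separable compact groups, and they attribute a similar unpublished
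result to M\"uger.  They also proved that a compact group that is
isocategorical to a compact connected group is isomorphic to it.  For
affine algebraic groups and their algebraic representations,
see~\cite{EG:Invariant}.  We know no earlier treatment of the unitary
representations of non-compact groups.

The known proofs use that representations of finite dimension
suffice, and that an equivalence preserves their dimensions and hence
comes from a dual \(2\)-cocycle.  Neither is available for a general
locally compact group.  We work with the regular representation
instead.  It absorbs all other representations in a natural way, and
this naturality produces equations of pentagon type.  That technique
is due to Pinzari and Roberts~\cite{Pinzari-Roberts} and was developed
further by Meyer and Roy~\cite{Meyer-Roy}.  We use it to find all
symmetries of the representation category and to prove that a
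symmetric fibre functor is unique.  These two facts give the
classification.

Connected groups need a further argument.  An abelian normal subgroup
of a compact connected group is central, and the proof
in~\cite{Neshveyev-Tuset} rests on this.  For connected algebraic
groups in characteristic zero, every relevant bicharacter comes from
an invariant cocycle~\cite{EG:Invariant}.  For a connected Lie group,
the subgroup may be neither central nor connected, and its dual may
carry no suitable invariant cocycle.  We identify the obstruction with
the monodromy of a double cover of the dual group.  It is controlled
by a function of three variables, given by winding numbers.  This
function turns out to be antisymmetric in the first two variables and
symmetric in the last two, and so it vanishes.  The same result
describes the tensor autoequivalences of the representation category
of a connected group.

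\section{Symmetries of representation categories}
\label{sec:symmetries}

In this section, we describe the symmetries of the representation
category through bicharacters.  For finite groups, such a description
is due to Davydov~\cite{Davydov:Quasitriangular}.  Then we show that
the category and its standard symmetry determine the group.

\begin{notation}
  All locally compact groups are Hausdorff and second countable, and
  isomorphisms between them are topological.  All Hilbert spaces are
  separable.  Let \(\Rep(G)\) be the category of strongly continuous
  unitary representations \((\sigma,H_\sigma)\) of~\(G\), with bounded
  intertwiners as arrows and with the usual tensor product.  We write
  \(\tau(K)\) for the trivial representation on a Hilbert space~\(K\),
  and \(\tau(\sigma)\) for \(\tau(H_\sigma)\).  The tensor flip is
  denoted by~\(\Sigma\), and we use the leg numbering notation.
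\end{notation}

A \emph{tensor functor}~\(F\) is a linear \(^*\)-functor with coherent
natural unitaries \(F(\sigma)\otimes F(\pi)\to F(\sigma\otimes\pi)\)
and \(\C\to F(\C)\).  Isomorphisms of tensor functors are natural
unitaries that are compatible with these.  A \emph{symmetry} is a
unitary symmetric braiding.  Tensor functors are not required to
preserve symmetries.

\begin{definition}
  Two locally compact groups \(G\) and~\(G'\) are
  \emph{isocategorical} if there is a tensor functor
  \(\Rep(G)\to\Rep(G')\) that is an equivalence of categories.  We
  call~\(G\) \emph{categorically rigid} if every locally compact group
  that is isocategorical to~\(G\) is isomorphic to~\(G\).
\end{definition}

Let~\(\rho\) be the right regular representation of~\(G\) on
\(H=L^2(G)\).  The formula \((U^\sigma f)(g)=\sigma(g)f(g)\) for
\(f\in L^2(G,H_\sigma)=H_\sigma\otimes H\) defines unitary
intertwiners
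\[
  U^\sigma\colon \sigma\otimes\rho\to\tau(\sigma)\otimes\rho.
\]
They are natural in~\(\sigma\) and satisfy
\begin{equation}
  \label{eq:absorber}
  U^{\sigma\otimes\pi}=U^\sigma_{13}U^\pi_{23},\qquad U^{\tau(K)}=1.
\end{equation}
So~\(\rho\) is a regular object as in~\cite{Pinzari-Roberts}, or a
natural right absorber as in \cite[Section~2]{Meyer-Roy}.  Put
\(U=U^\rho\).  Naturality for the arrow~\(U^\sigma\) itself gives
\begin{equation}
  \label{eq:pentagon}
  U^\sigma_{12}U^\sigma_{13}U_{23}=U_{23}U^\sigma_{12}.
\end{equation}
The von Neumann algebra \(M=\rho(G)''\) has the cocommutative
comultiplication \(\Delta(x)=U^*(1\otimes x)U\), which maps
\(\rho(g)\) to \(\rho(g)\otimes\rho(g)\).

We shall use three classical results.
\begin{enumerate}
\item[(E)] The map~\(\rho\) is an isomorphism of topological groups
  from~\(G\) onto the group of unitaries \(x\in M\) with
  \(\Delta(x)=x\otimes x\), equipped with the strong topology
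  \cite{Eymard,Tatsuuma}.
\item[(T)] A unital von Neumann subalgebra \(N\subseteq M\) with
  \(\Delta(N)\subseteq N\vtimes N\) is equal to \(\rho(A)''\) for a
  unique closed subgroup \(A\subseteq G\), namely,
  \(A=\{g:\rho(g)\in N\}\) \cite{Takesaki-Tatsuuma}.
\item[(Z)] Let~\(f\) be a measurable map from a locally compact group
  to a Polish group.  If \(f(xy)=f(x)f(y)\) for almost all \((x,y)\),
  then~\(f\) agrees almost everywhere with a continuous homomorphism.
  If the equation holds everywhere, then~\(f\) is continuous
  \cite[Appendix~B]{Zimmer}.
\end{enumerate}

Let \(A\subseteq G\) be a closed abelian normal subgroup.  Then~\(G\)
acts on its dual~\(\hat A\) by \((g\chi)(a)=\chi(g^{-1}ag)\).  The
restriction of a representation~\(\sigma\) to~\(A\) has a spectral
measure on~\(\hat A\).  We write \(\sigma[f]\) for the integral of a
bounded Borel function~\(f\) against it, so that the function
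\(\chi\mapsto\chi(a)\) gives~\(\sigma(a)\).  Then
\begin{equation}
  \label{eq:covariance}
  \sigma(g)\sigma[f]\sigma(g)^*=\sigma[f\circ g^{-1}].
\end{equation}
Similarly, a bounded Borel function~\(f\) on \(\hat A\times\hat A\)
gives an operator \((\sigma,\pi)[f]\) on \(H_\sigma\otimes H_\pi\).
If \(f(\chi,\xi)=h(\chi\xi)\), then
\((\sigma,\pi)[f]=(\sigma\otimes\pi)[h]\).

\begin{definition}
  A \emph{skew pair} for~\(G\) consists of a closed abelian normal
  subgroup~\(A\) and a continuous \(G\)-invariant bicharacter
  \(R\colon\hat A\times\hat A\to\T\) with
  \(R(\chi,\xi)R(\xi,\chi)=1\).  It is \emph{alternating} if
  \(R(\chi,\chi)=1\) for all~\(\chi\).  It is \emph{nondegenerate} if
  \(R(\chi,\cdot)=1\) only for \(\chi=1\).
\end{definition}

A skew pair gives a continuous homomorphism
\begin{equation}
  \label{eq:r}
  r\colon\hat A\to A,\qquad \chi(r(\xi))=R(\chi,\xi).
\end{equation}
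The pair is nondegenerate if and only if~\(r\) has dense range.

\begin{example}
  \label{exa:symmetries}
  For a skew pair \((A,R)\), let
  \(c^R_{\sigma,\pi}=\Sigma\circ(\sigma,\pi)[R]\).  These natural
  unitaries are intertwiners by~\eqref{eq:covariance}.  They form a
  symmetry~\(c^R\) because~\(R\) is a skew bicharacter.

  Let \(u\in G\) be central with \(u^2=1\), and let~\(A\)
  contain~\(u\).  Put \(R_u(\chi,\xi)=-1\) if \(\chi(u)=\xi(u)=-1\)
  and \(R_u(\chi,\xi)=1\) otherwise.  The resulting symmetry~\(c^u\)
  does not depend on~\(A\).  It is the flip if \(u=1\).  If
  \(\sigma(u)=-1\), then \(c^u_{\sigma,\sigma}=-\Sigma\).
\end{example}

\begin{proposition}
  \label{pro:symmetries}
  Every symmetry of \(\Rep(G)\) is equal to~\(c^R\) for a unique
  nondegenerate skew pair \((A,R)\).
\end{proposition}

\begin{proof}
  Let~\(c\) be a symmetry and put
  \(\Rm^{\sigma,\pi}=\Sigma c_{\sigma,\pi}\), a unitary on
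  \(H_\sigma\otimes H_\pi\).  The axioms for a symmetry give
  \[
    \Rm^{\sigma_1\otimes\sigma_2,\pi}
    =\Rm^{\sigma_1,\pi}_{13}\Rm^{\sigma_2,\pi}_{23},\qquad
    \Sigma\Rm^{\pi,\sigma}\Sigma=(\Rm^{\sigma,\pi})^*.
  \]
  Naturality for the arrows \(\C\to\tau(K)\) shows that
  \(\Rm^{\tau(K),\pi}=1\).  Then naturality for~\(U^\sigma\) becomes
  \begin{equation}
    \label{eq:R-pentagon}
    U^\sigma_{12}\Rm^{\sigma,\pi}_{13}\Rm^{\rho,\pi}_{23}
    =\Rm^{\rho,\pi}_{23}U^\sigma_{12}.
  \end{equation}
  So \(\Rm=\Rm^{\rho,\rho}\) determines all \(\Rm^{\pi,\rho}\), hence
  all \(\Rm^{\rho,\pi}\), and hence all \(\Rm^{\sigma,\pi}\).  Thus it
  suffices to write \(\Rm=(\rho,\rho)[R]\).

  By naturality, \(\Rm\) commutes with \(M'\otimes1\) and
  \(1\otimes M'\).  So \(\Rm\in M\vtimes M\).
  Equation~\eqref{eq:R-pentagon} for \(\sigma=\pi=\rho\) reads
  \begin{equation}
    \label{eq:R-bicharacter}
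    (\Delta\otimes\Id)(\Rm)=\Rm_{13}\Rm_{23}.
  \end{equation}
  As~\(\Delta\) is cocommutative, \(\Rm_{13}\) commutes with the
  unitary~\(\Rm_{23}\), and so also with its adjoint.  Therefore, the
  slices \((\omega\otimes\Id)(\Rm)\) for \(\omega\in M_*\) generate a
  commutative von Neumann algebra \(N\subseteq M\).  The slices
  \((\Id\otimes\omega)(\Rm)\) generate~\(N\) as well because
  \(\Sigma\Rm\Sigma=\Rm^*\).  Hence \(\Rm\in N\vtimes N\),
  and~\eqref{eq:R-bicharacter} implies
  \(\Delta(N)\subseteq N\vtimes N\).  By~(T), \(N=\rho(A)''\) for a
  closed subgroup~\(A\), which must be abelian.  Since~\(\Rm\) is an
  intertwiner, it commutes with \(\rho(g)\otimes\rho(g)\) for all
  \(g\in G\).  So \(\rho(g)\) normalises~\(N\), and~\(A\) is normal.

  The restriction of~\(\rho\) to~\(A\) is a multiple of the regular
  representation of~\(A\).  So \(f\mapsto\rho[f]\) is an isomorphism
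  \(L^\infty(\hat A)\cong N\), and \(\Rm=(\rho,\rho)[R]\) for a Borel
  function \(R\colon\hat A\times\hat A\to\T\).  The equations
  for~\(\Rm\) say that
  \[
    R(\chi_1\chi_2,\xi)=R(\chi_1,\xi)R(\chi_2,\xi),\qquad
    R(\chi,\xi)R(\xi,\chi)=1
  \]
  almost everywhere.  By~(Z), for almost every~\(\xi\) there is
  \(r(\xi)\in A\) with \(R(\chi,\xi)=\chi(r(\xi))\) for almost
  all~\(\chi\).  The map~\(r\) is measurable because~\(A\) embeds
  homeomorphically into \(L^\infty(\hat A)\) with the weak\(^*\)
  topology.  It is multiplicative almost everywhere.  Using~(Z) again,
  we may change~\(R\) on a null set to a continuous bicharacter.  This
  is skew, and it is \(G\)-invariant because~\(\Rm\) commutes with
  \(\rho(g)\otimes\rho(g)\).

  For any skew pair, the slices of \((\rho,\rho)[R]\) over the second
  leg are the operators \(\int f(\xi)\rho(r(\xi))\,d\xi\) with
  \(f\in L^1(\hat A)\).  They generate \(\rho(r(\hat A))''\).  In our
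  case, this is \(\rho(A)''\).  So~\(r\) has dense range by~(T).
  The same observation shows that \((\rho,\rho)[R]\) determines the
  subgroup~\(A\) of a nondegenerate pair.  Then it determines~\(R\) as
  well.
\end{proof}

\subsection{Symmetric fibre functors}

A \emph{fibre functor} on \(\Rep(G)\) is a faithful tensor
functor~\(F\) to Hilbert spaces that is normal on the von Neumann
algebras of self-intertwiners.  We use its tensor structure to
identify \(F(\sigma\otimes\pi)\) with \(F(\sigma)\otimes F(\pi)\).  A
vector \(\eta\in K\) gives an arrow
\(\lvert\eta\rangle\colon\C\to\tau(K)\).  The map
\(\eta\mapsto F(\lvert\eta\rangle)1\) is an isometry
\(K\to F(\tau(K))\), and it is onto because~\(F\) is normal.  We
identify these two spaces.  Then~\(F\) acts as the identity on arrows
between trivial representations.  It also maps the flip
\(\tau(K)\otimes\sigma\to\sigma\otimes\tau(K)\) to the flip, as we see
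by composing with \(\lvert\eta\rangle\otimes1\).

For a compact group, a symmetric dual cocycle is a coboundary because
the associated ergodic action is on a commutative algebra; see
\cite{Wassermann,Neshveyev-Tuset}.  In the following proof, the
corresponding commutative algebra comes from the operators~\(U^\sigma\).

\begin{proposition}
  \label{pro:fibre}
  Let \(u\in G\) be central with \(u^2=1\).  Let~\(F\) be a fibre
  functor on \(\Rep(G)\) that maps the symmetry~\(c^u\) to the flip.
  Then \(u=1\) and~\(F\) is isomorphic to the forgetful functor.
\end{proposition}

\begin{proof}
  Let \(L=F(\rho)\), which is non-zero, and let
  \[
    X^\sigma=F(U^\sigma)\colon F(\sigma)\otimes L\to H_\sigma\otimes L.
  \]
  These unitaries satisfy
  \begin{equation}
    \label{eq:X}
    (a\otimes1)X^\sigma=X^\pi(F(a)\otimes1),\qquad
    X^{\sigma\otimes\pi}=X^\sigma_{13}X^\pi_{23},\qquad
    X^{\tau(K)}=1,
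  \end{equation}
  where \(a\colon\sigma\to\pi\) is any arrow.  The second equation
  follows from~\eqref{eq:absorber} because both flips in
  \(U^\sigma_{13}=\Sigma_{12}U^\sigma_{23}\Sigma_{12}\) involve a
  trivial representation.  For \(a=U^\sigma\), we get
  \begin{equation}
    \label{eq:X-pentagon}
    U^\sigma_{12}X^\sigma_{13}X^\rho_{23}=X^\rho_{23}X^\sigma_{12}.
  \end{equation}

  Let~\(\sigma\) be a representation with \(\sigma(u)=\varepsilon\)
  for a sign~\(\varepsilon\), and write \(X=X^\sigma\).  The
  arrow \(c^u_{\sigma,\sigma}=\varepsilon\Sigma\) is mapped
  to~\(\Sigma\) by~\(F\).  So~\eqref{eq:X} gives
  \(X_{13}X_{23}=\varepsilon X_{23}X_{13}\).  We multiply
  by~\(X_{23}^*\) on both sides to get
  \(X_{23}^*X_{13}=\varepsilon X_{13}X_{23}^*\).  Hence any two
  operators \(x,y\in\Bound(L)\) of the form
  \((\langle\eta\rvert\otimes1)X(\lvert\zeta\rangle\otimes1)\) satisfy
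  \begin{equation}
    \label{eq:slices}
    xy=\varepsilon yx,\qquad y^*x=\varepsilon xy^*.
  \end{equation}
  If \(u\neq1\), then~\(\rho\) has a non-zero
  subrepresentation~\(\sigma\) with \(\varepsilon=-1\).  Then
  \(x^*x+xx^*=0\) for all slices~\(x\), so that \(X=0\).  This is
  impossible for a unitary.  Thus \(u=1\).

  Now~\eqref{eq:slices} applies to \(\sigma=\rho\) with
  \(\varepsilon=1\).  So the slices of~\(X^\rho\) generate a
  commutative von Neumann algebra on~\(L\).  Identify it with
  \(L^\infty(Y)\) for a standard probability space~\(Y\).  Then
  \(X^\rho\in\Bound(L,H)\vtimes L^\infty(Y)\) is a measurable field of
  unitaries \(v_y\colon L\to H\), \(y\in Y\).
  Equation~\eqref{eq:X-pentagon} for \(\sigma=\rho\) says that
  \[
    U(v_y\otimes v_y)=(1\otimes v_y)X^\rho
  \]
  for almost all~\(y\).  Fix one such~\(y\) and let \(v=v_y\).  Put
  \(\tilde X^\sigma=(1\otimes v)X^\sigma(1\otimes v^*)\).  Then
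  \(\tilde X^\rho=U(v\otimes1)\).  Conjugating the third leg
  in~\eqref{eq:X-pentagon} by~\(v\) gives
  \[
    U^\sigma_{12}\tilde X^\sigma_{13}U_{23}=U_{23}\tilde X^\sigma_{12}
  \]
  for all~\(\sigma\).  We compare this with~\eqref{eq:pentagon}.  The
  unitary \(Z=(U^\sigma)^*\tilde X^\sigma\) satisfies
  \(U_{23}Z_{12}U_{23}^*=Z_{13}\).  So each slice \(z\in\Bound(H)\)
  of~\(Z\) over the first leg satisfies
  \(U(z\otimes1)U^*=1\otimes z\).  The left side commutes with
  \(1\otimes L^\infty(G)\), so that \(z\in L^\infty(G)\).  Then the
  equation says that \(\rho(g)z\rho(g)^*=z(g)\cdot1\) for almost
  all~\(g\).  Thus~\(z\) is a scalar.  It follows that
  \[
    \tilde X^\sigma=U^\sigma(v_\sigma\otimes1)
  \]
  for unitaries \(v_\sigma\colon F(\sigma)\to H_\sigma\).  Finally,
  \eqref{eq:X} and the corresponding properties of~\(U^\sigma\) give
  \(av_\sigma=v_\pi F(a)\),
  \(v_{\sigma\otimes\pi}=v_\sigma\otimes v_\pi\) and \(v_{\C}=1\).
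\end{proof}

\begin{corollary}
  \label{cor:symmetric}
  Let \(\Phi\colon\Rep(G)\to\Rep(G')\) be a tensor equivalence that
  maps~\(c^u\) to the flip.  Then \(u=1\), and~\(\Phi\) is isomorphic
  to the functor \(\sigma\mapsto\sigma\circ f\) for an isomorphism
  \(f\colon G'\to G\).  The latter is unique up to an inner
  automorphism of~\(G\).
\end{corollary}

\begin{proof}
  Let~\((\eta_\sigma)\) be an automorphism of the forgetful tensor
  functor on \(\Rep(G)\).  Naturality gives
  \(U^\sigma(\eta_\sigma\otimes\eta_\rho)=(1\otimes\eta_\rho)U^\sigma\)
  and \(\eta_\rho\in M\).  By~(E), \(\eta_\rho=\rho(g)\) for some
  \(g\in G\), and then \(\eta_\sigma=\sigma(g)\) for all~\(\sigma\).
  So~\(G\) is the automorphism group of the forgetful functor, with
  the topology of pointwise strong convergence.  The same holds
  for~\(G'\).

  The equivalence~\(\Phi\) is normal because it restricts to
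  \(^*\)-isomorphisms of von Neumann algebras.  Its composite~\(F\)
  with the forgetful functor of~\(G'\) is therefore a fibre functor.
  The automorphism group of~\(F\) is~\(G'\).
  Proposition~\ref{pro:fibre} gives \(u=1\) and an
  isomorphism~\((v_\sigma)\) from~\(F\) to the forgetful functor
  of~\(G\).  This induces an isomorphism \(f\colon G'\to G\) with
  \(v_\sigma\Phi(\sigma)(g')v_\sigma^*=\sigma(f(g'))\).  An
  isomorphism between the functors for two choices of~\(f\) is an
  automorphism of the forgetful functor.  So the two choices are
  conjugate.
\end{proof}

\section{Twists of locally compact groups}
\label{sec:twists}

We attach a group~\(G_R\) to each alternating skew pair and show that
these are all the groups that are isocategorical to~\(G\).  For finite
groups, \(G_R\) is the group constructed by cocycles
in~\cite{EG:Isocategorical}.  In order to get its topology, we define
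it through automorphisms of a Heisenberg group, like Weil's
pseudosymplectic group~\cite{Weil}.

Let~\(B\) be a locally compact abelian group with a continuous
alternating bicharacter~\(R\).  A \emph{Heisenberg extension}
for~\(R\) is a central extension of locally compact groups
\(\T\to E\to B\), written \(x\mapsto\bar x\), such that
\[
  yx=R(\bar x,\bar y)\,xy\qquad\text{for all }x,y\in E.
\]
The next lemma belongs to the theory of multipliers on abelian groups,
see~\cite{Kleppner}.  We prove it because we cannot assume~\(B\) to be
\(2\)-divisible.

\begin{lemma}
  \label{lem:Heisenberg}
  A Heisenberg extension for~\(R\) exists and is unique up to
  isomorphism of extensions.  Every automorphism of~\(B\) that
  preserves~\(R\) lifts to an automorphism of~\(E\) that fixes~\(\T\)
  pointwise.
\end{lemma}

\begin{proof}
  The group~\(B\) has an open subgroup \(\R^n\times K\) with
  compact~\(K\).  The homomorphism \(K\to\hat K\) given by~\(R\) has
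  open kernel because~\(\hat K\) is discrete.  Replacing~\(K\) by this
  kernel, we arrange that \(R(K,K)=1\).  Choose a countable free
  abelian group~\(D\) and extend the inclusion of \(\R^n\times K\) to
  a surjection
  \[
    B'=\R^n\times K\times D\to B.
  \]
  Its kernel~\(D_0\) meets \(\R^n\times K\) trivially.  So it is
  discrete and free abelian.  Let~\(R'\) be the pull-back of~\(R\).
  Write \(x_0,x_1,x_2,\dotsc\) for the components of \(x\in B'\) in
  \(\R^n\), \(K\) and the summands~\(\Z\) of~\(D\).  The continuous
  bicharacter
  \[
    \beta(x,y)=R'(x_0/2,y_0)\prod_{i<j}R'(x_i,y_j)
  \]
  satisfies \(\beta(x,y)\beta(y,x)^{-1}=R'(x,y)\).  So
  \(E'=\T\times B'\) with the product
  \((s,x)(t,y)=(st\beta(y,x),xy)\) is a Heisenberg extension
  for~\(R'\).  The preimage of~\(D_0\) is central in~\(E'\).
  Since~\(D_0\) is free, it lifts to a discrete central subgroup
  of~\(E'\).  The quotient by this subgroup is a Heisenberg extension
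  for~\(R\).

  The Baer difference of two Heisenberg extensions for~\(R\) is an
  abelian extension of~\(B\) by~\(\T\).  It splits because the
  identity character of~\(\T\) extends.  This proves uniqueness.  The
  last claim follows by comparing~\(E\) with its pull-back along the
  given automorphism.
\end{proof}

Let \((A,R)\) be an alternating skew pair for~\(G\), possibly
degenerate.  Put \(Q=G/A\) and let~\(E\) be the Heisenberg extension
of~\(\hat A\) for~\(R\).  The group \(\Aut(E)\) is Polish for the
topology of locally uniform convergence of automorphisms and their
inverses.  Let \(P\subseteq Q\times\Aut(E)\) be the closed subgroup of
pairs \((q,p)\) such that~\(p\) fixes~\(\T\) pointwise and induces the
action of~\(q\) on~\(\hat A\).  We usually write~\(p\) for such a
pair.  The projection \(P\to Q\) is onto by
Lemma~\ref{lem:Heisenberg}.  Its kernel consists of the automorphisms
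\[
  j(a)\colon x\mapsto\bar x(a)\,x,\qquad a\in A.
\]
By the open mapping theorem for Polish groups, \(A\to P\to Q\) is an
extension of topological groups.  So~\(P\) is locally compact.  If
\(p\in P\) and \(g\in G\) have the same image in~\(Q\), then
\(pj(a)p^{-1}=j(gag^{-1})\).  Thus \(G\) and~\(P\) are extensions
of~\(Q\) by the same \(Q\)-module~\(A\).

\begin{definition}
  The \emph{twist} of~\(G\) by \((A,R)\) is the Baer sum
  \[
    G_R=(G\times_Q P)\bigm/\{(a,j(a)^{-1}):a\in A\}.
  \]
\end{definition}

This is a locally compact group, and it is again an extension of~\(Q\)
by the \(Q\)-module~\(A\).  Here \(a\in A\) is identified with the
class of \((a,1)\).  We say that~\(P\) \emph{splits} if \(P\to Q\) has
a continuous homomorphic section~\(\alpha\).  In that case,
\(g\mapsto[(g,\alpha(gA))]\) is a continuous bijective homomorphism.
Hence
\begin{equation}
  \label{eq:split}
  G_R\cong G\qquad\text{if }P\text{ splits.}
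\end{equation}

\begin{proposition}
  \label{pro:twist}
  There is a tensor equivalence \(T\colon\Rep(G)\to\Rep(G_R)\) that
  maps \(c^{RR'}\) to~\(c^{R'}\) for every skew pair of the form
  \((A,R')\).  In particular, it maps~\(c^R\) to the flip.
\end{proposition}

\begin{proof}
  Choose a Borel section \(s\colon\hat A\to E\) with \(s(1)=1\).
  Define Borel functions with values in~\(\T\) by
  \[
    s(\chi)s(\xi)=\psi(\chi,\xi)s(\chi\xi),\qquad
    p\bigl(s(p^{-1}\chi)\bigr)=z_p(\chi)s(\chi)
  \]
  for \(p\in P\).  Then~\(\psi\) is a normalised \(2\)-cocycle with
  \(\psi(\xi,\chi)=R(\chi,\xi)\psi(\chi,\xi)\), and
  \begin{gather}
    \label{eq:z1}
    z_{pp'}(\chi)=z_p(\chi)z_{p'}(p^{-1}\chi),\qquad
    z_{j(a)}(\chi)=\chi(a),\\
    \label{eq:z2}
    \psi(\chi,\xi)z_p(\chi)z_p(\xi)
    =z_p(\chi\xi)\psi(p^{-1}\chi,p^{-1}\xi).
  \end{gather}
  The last equation follows by applying~\(p\) to
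  \(s(p^{-1}\chi)s(p^{-1}\xi)\).

  For a representation~\(\sigma\) of~\(G\) and
  \((g,p)\in G\times_QP\), let
  \[
    (T\sigma)(g,p)=\sigma[z_p]\sigma(g).
  \]
  This is a homomorphism by \eqref{eq:covariance} and~\eqref{eq:z1}.
  It is Borel because \((p,\chi)\mapsto z_p(\chi)\) is, and hence it
  is continuous by~(Z).  It is trivial on \((a,j(a)^{-1})\).
  So~\(T\sigma\) is a representation of~\(G_R\), and it agrees
  with~\(\sigma\) on~\(A\).  Conversely, if~\(\pi\) is a
  representation of~\(G_R\), then \((g,p)\mapsto\pi[z_p]^*\pi(g,p)\)
  is a representation of \(G\times_QP\) that is trivial on
  \((1,j(a))\).  So it descends to~\(G\).  The two constructions are
  inverse to each other.  An intertwiner for \(G\) or for~\(G_R\)
  intertwines the spectral measures on~\(\hat A\).  So both
  constructions preserve the spaces of intertwiners.  Thus~\(T\) is an
  isomorphism of categories that acts identically on arrows.

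  By \eqref{eq:covariance} and~\eqref{eq:z2}, the natural unitary
  \(\Psi_{\sigma,\pi}=(\sigma,\pi)[\psi]\) is an intertwiner
  \(T\sigma\otimes T\pi\to T(\sigma\otimes\pi)\).  The cocycle
  identity for~\(\psi\) says that these unitaries make~\(T\) a tensor
  functor.  The relation between \(\psi\) and~\(R\) gives
  \(\Psi_{\pi,\sigma}\,c^{R'}_{T\sigma,T\pi}
  =c^{RR'}_{\sigma,\pi}\,\Psi_{\sigma,\pi}\).
\end{proof}

\begin{theorem}
  \label{the:classification}
  Two locally compact groups \(G\) and~\(G'\) are isocategorical if
  and only if \(G'\cong G_R\) for a nondegenerate alternating skew
  pair \((A,R)\) for~\(G\).  More precisely, let
  \(\Phi\colon\Rep(G)\to\Rep(G')\) be a tensor equivalence.  Then
  there is a unique such pair for which~\(\Phi\) maps~\(c^R\) to the
  flip, and~\(\Phi\) is isomorphic to
  \(\sigma\mapsto(T\sigma)\circ f\) for an isomorphism
  \(f\colon G'\to G_R\).
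\end{theorem}

\begin{proof}
  The groups \(G\) and~\(G_R\) are isocategorical by
  Proposition~\ref{pro:twist}.  Conversely, pull the flip back
  along~\(\Phi\).  By Proposition~\ref{pro:symmetries}, the result
  is~\(c^R\) for a unique nondegenerate skew pair \((A,R)\).  The
  function \(\chi\mapsto R(\chi,\chi)\) is a \(G\)-invariant
  continuous character with values in \(\{\pm1\}\).  So it is
  \(\chi\mapsto\chi(u)\) for an element \(u\in A\) with \(u^2=1\) that
  is fixed by~\(Q\).  The bicharacter \(R_0=RR_u\) is alternating, and
  \(R=R_0R_u\).  The element~\(u\) is central in~\(G_{R_0}\).  The
  equivalence \(T\colon\Rep(G)\to\Rep(G_{R_0})\) maps \(c^R\)
  to~\(c^u\).  So \(\Phi\circ T^{-1}\) maps~\(c^u\) to the flip.
  Corollary~\ref{cor:symmetric} shows that \(u=1\), so that \(R=R_0\)
  is alternating.  It also provides the isomorphism~\(f\).
\end{proof}

\begin{corollary}
  A countable discrete group without non-trivial finite normal
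  \(2\)-subgroups is categorically rigid.  In particular, this applies
  to torsion-free groups.
\end{corollary}

\begin{proof}
  Let \((A,R)\) be a nondegenerate alternating skew pair.  The map
  in~\eqref{eq:r} goes from a compact to a discrete group and has
  dense range.  So~\(A\) is finite.  Its Sylow \(2\)-subgroup is
  normal in~\(G\) and hence trivial.  Then square roots in~\(\hat A\)
  exist and are unique.  As in~\cite{EG:Isocategorical}, we may
  define~\(E\) by the invariant cocycle
  \(\psi(\chi,\xi)=R(\xi^{1/2},\chi)\).  Thus~\(P\) splits.
\end{proof}

\begin{example}
  Non-compact subgroups~\(A\) are needed in
  Theorem~\ref{the:classification}.  Let \(k=\F_2(\!(t)\!)\), and let
  \(e(x)=(-1)^{x_0}\), where~\(x_0\) is the constant term of
  \(x\in k\).  Let \(A=k^{2n}\) with \(n\ge3\) and with the standard
  symplectic form~\(\omega\).  Put \(G=A\rtimes\Sp_{2n}(k)\).  A
  non-trivial normal subgroup of~\(G\) meets~\(A\) non-trivially
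  because~\(A\) is its own centraliser.  Then it contains~\(A\)
  because \(\Sp_{2n}(k)\) is transitive on \(A\setminus\{0\}\).
  So~\(G\) has no non-trivial compact normal subgroup.

  Identify \(\hat A\) with~\(A\) by \(e\circ\omega\) and let
  \(R=e\circ\omega\).  Then \(G_R\cong P\) because~\(G\) is a split
  extension.  We claim that \(P\not\cong G\).  The group
  \(\Sp_{2n}(k)\) is simple and non-abelian.  So~\(A\) is the largest
  abelian normal subgroup of both \(G\) and~\(P\).  An isomorphism
  would therefore give a homomorphic section for
  \(P\to\Sp_{2n}(k)\).  By restriction, the action of
  \(\Sp_{2n}(\F_2)\) on~\(\F_2^{2n}\) would lift to the Heisenberg
  extension of~\(\F_2^{2n}\).  There is no such lift for \(n\ge3\),
  see~\cite{Griess} or \cite[Theorem~4.1]{EG:Isocategorical}.
\end{example}

\section{Rigidity of connected groups}
\label{sec:connected}

We now turn to connected groups.  We state the result and a
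consequence for autoequivalences first.  The rest of the section
constructs a splitting of~\(P\), first for Lie groups and then by
approximation.

\begin{theorem}
  \label{the:connected}
  Let~\(G\) be a connected locally compact group.  Then~\(P\) splits
  for every nondegenerate alternating skew pair for~\(G\).
  Hence~\(G\) is categorically rigid.
\end{theorem}

The second statement follows from the first by
Theorem~\ref{the:classification} and~\eqref{eq:split}.

Let \(\Aut^\otimes(\Rep(G))\) be the group of isomorphism classes of
tensor autoequivalences.  By Corollary~\ref{cor:symmetric}, those that
preserve the flip form a subgroup isomorphic to \(\Out(G)\).  The last
formula in the next corollary was proved for compact connected groups
in~\cite{Neshveyev-Tuset}.

\begin{corollary}
  Let~\(G\) be connected.  Pulling back the flip gives a bijection
  from \(\Out(G)\backslash\Aut^\otimes(\Rep(G))\) to the set of
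  nondegenerate alternating skew pairs for~\(G\).  Assume also that
  all abelian normal subgroups lie in the centre~\(Z\), as is the case
  for semisimple Lie groups.  Then, in terms of Borel cohomology,
  \[
    \Aut^\otimes(\Rep(G))\cong H^2(\hat Z,\T)\rtimes\Out(G).
  \]
\end{corollary}

\begin{proof}
  The map is well defined by Theorem~\ref{the:classification} and
  injective by Corollary~\ref{cor:symmetric}.  It is surjective by
  Proposition~\ref{pro:twist} and Theorem~\ref{the:connected}.  A
  normalised Borel cocycle~\(\psi\) on~\(\hat Z\) defines the tensor
  structure \((\sigma,\pi)[\psi]\) on the identity functor.  This
  gives a homomorphism \(H^2(\hat Z,\T)\to\Aut^\otimes(\Rep(G))\)
  whose image is normalised by \(\Out(G)\).  The group
  \(H^2(\hat Z,\T)\) classifies central extensions.  So
  Lemma~\ref{lem:Heisenberg} identifies it with the group of
  alternating bicharacters on~\(\hat Z\).  Dividing by the radical
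  identifies these with the nondegenerate alternating skew pairs
  \((A,R)\) with \(A\subseteq Z\).  Under our assumption, it follows
  that \(H^2(\hat Z,\T)\) maps bijectively onto the coset space.
\end{proof}

Let \((A,R)\) be an alternating skew pair.  Inversion in~\(\hat A\)
preserves~\(R\).  So it lifts to an automorphism~\(\iota\) of~\(E\)
that fixes~\(\T\) pointwise.  We fix such a lift and look for an
action of~\(Q\) on~\(E\) that commutes with it.  The same device
rigidifies theta groups in Mumford's work~\cite{Mumford}.  Let
\[
  S=\{x\in E:\iota(x)x=1\}.
\]
For \(x\in E\) and \(t\in\T\), we have \(\iota(x)x\in\T\) and
\(\iota(tx)tx=t^2\iota(x)x\).  So~\(S\) meets each fibre of
\(E\to\hat A\) in exactly two points, which differ by a sign.

\begin{definition}
  An \emph{even lift} is a continuous action of~\(Q\) on~\(E\) by
  automorphisms that fix~\(\T\) pointwise, commute with~\(\iota\), and
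  induce the given action on~\(\hat A\).
\end{definition}

An even lift splits~\(P\).  If~\(Q\) is connected, then there is at
most one even lift.  Indeed, two even lifts \(\alpha\) and~\(\alpha'\)
preserve~\(S\).  So \(q\mapsto\alpha_q(x)\alpha'_q(x)^{-1}\) is a
continuous map to \(\{\pm1\}\) for \(x\in S\).  It must be constant
equal to~\(1\), and \(E=\T\cdot S\).

\begin{example}
  Let \(G=(\R\times\T)\rtimes\R\), where \(x\in\R\) acts by
  \((y,z)\mapsto(y,e^{2\pi ixy}z)\).  Let \(A=\Z\times\T\).  Then
  \(x\) acts on \(\hat A=\T\times\Z\) by
  \((\theta,m)\mapsto(e^{-2\pi ixm}\theta,m)\).  The bicharacter
  \(R((\theta,m),(\theta',m'))=\theta^{m'}(\theta')^{-m}\) is
  invariant, alternating and nondegenerate.  We may take
  \(E=\T\times\hat A\) with the cocycle \((\theta')^m\), and
  \(\iota(t,\theta,m)=(t,\theta^{-1},-m)\).  The even lift is
  \[
    x\cdot(t,\theta,m)=(e^{-\pi ixm^2}t,e^{-2\pi ixm}\theta,m).
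  \]
  Any other continuous lift of the action of~\(\R\) differs from this
  by a factor \(e^{i\lambda xm}\) with \(\lambda\in\R\).  Then
  \(x=1/m\) acts on the fibre over \((\theta,m)\) by
  \((-1)^me^{i\lambda}\).  This cannot be~\(1\) for both \(m=1\) and
  \(m=2\).  So~\(R\) does not come from an invariant Borel cocycle
  on~\(\hat A\).

  The element \(x=1\) acts trivially on~\(\hat A\), but not on~\(E\).
  So the disconnected group \(A\rtimes\R/\Z\) has no even lift.  Thus
  our proof has to use that~\(G\) is connected, and not merely
  that~\(Q\) is.
\end{example}

Let~\(G\) be a connected Lie group and~\(A\) a closed abelian normal
subgroup.  For \(a,b\in A\) and \(\chi\in\hat A\), choose a
path~\((g_t)\) in~\(G\) from~\(1\) to~\(a\).  Let
\[
  w(a,b,\chi)\in\Z
\]
be the winding number of the loop \(t\mapsto\chi(g_tbg_t^{-1})\)
in~\(\T\).

\begin{lemma}
  \label{lem:winding}
  The number \(w(a,b,\chi)\) does not depend on the path.  It is
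  continuous in \((a,b)\), and
  \[
    w(b,a,\chi)=w(a^{-1},b,\chi)=-w(a,b,\chi).
  \]
\end{lemma}

\begin{proof}
  Let~\(\tilde G\) be the universal cover of~\(G\), and let~\(V\) be
  the identity component of the preimage of~\(A\).  A connected closed
  normal subgroup of a simply connected Lie group is simply connected
  \cite[Theorem~3.18.2]{Varadarajan}.  So the pull-back of~\(\chi\)
  to~\(V\) is \(e^{2\pi i\tilde\chi}\) for a continuous homomorphism
  \(\tilde\chi\colon V\to\R\).  Lift~\((g_t)\) to a path from~\(1\) to
  some~\(\tilde a\), and lift~\(b\) to~\(\tilde b\).  The commutators
  \([\tilde g_t,\tilde b]=\tilde g_t\tilde b\tilde g_t^{-1}\tilde
  b^{-1}\) form a path in~\(V\) that starts at~\(1\).  Hence
  \[
    w(a,b,\chi)=\tilde\chi([\tilde a,\tilde b]).
  \]
  The kernel of \(\tilde G\to G\) is central.  So
  \([\tilde a,\tilde b]\) depends only on \(a\) and~\(b\), and it does
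  so continuously.  It lies in that kernel because~\(A\) is abelian.
  Therefore,
  \([\tilde a^{-1},\tilde b]=[\tilde b,\tilde a]
  =[\tilde a,\tilde b]^{-1}\).
\end{proof}

\begin{lemma}
  \label{lem:Lie}
  Let~\(G\) be a connected Lie group and let \((A,R)\) be an
  alternating skew pair, possibly degenerate.  If \(w=0\), then there
  is an even lift for any choice of~\(\iota\).
\end{lemma}

\begin{proof}
  The component group \(A/A^0\) is a quotient of \(\pi_1(Q)\) and
  hence finitely generated.  So \(A\) and~\(\hat A\) are products of a
  vector group, a torus and a finitely generated abelian group.  In
  particular, \(A[2]=\{a\in A:a^2=1\}\) is finite.  Being extensions
  of Lie groups, \(E\) and~\(P\) are Lie groups.  So \(E\to\hat A\) is
  locally trivial, and \(S\to\hat A\) is a double cover.

  Let \(C\subseteq P\) be the closed subgroup of elements that commute
  with~\(\iota\).  For \(p\in P\), the automorphism
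  \(\iota p\iota^{-1}p^{-1}\) acts trivially on \(\T\) and~\(\hat A\).
  So it is \(j(\kappa(p))\) for a continuous map
  \(\kappa\colon P\to A\), and \(C=\kappa^{-1}(1)\).  Since
  \(\iota j(a)\iota^{-1}=j(a^{-1})\), we get
  \[
    \kappa(j(a)p)=a^{-2}\kappa(p).
  \]
  Any \(q\in Q\) has a preimage~\(p\) in the identity component
  of~\(P\).  Then \(\kappa(p)\) lies in the divisible group~\(A^0\).
  So \(\kappa(p)=a^2\) for some \(a\in A\), and \(j(a)p\in C\).  Thus
  \(C\to Q\) is surjective, with the finite kernel \(j(A[2])\).  Hence
  the identity component~\(C^0\) is a covering group of~\(Q\).  We
  will show that the covering map is injective.  Its inverse is then
  an even lift.

  Let \(j(a)\in C^0\) and choose a path~\((p_t)\) in~\(C\) from~\(1\)
  to~\(j(a)\).  Its image in~\(Q\) is a loop.  Lift this loop to a
  path~\((g_t)\) in~\(G\) from~\(1\) to some \(a'\in A\).  Let
  \(\chi\in\hat A\).  For each \(b\in A\), the loop
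  \(t\mapsto(g_t\chi)(b)=\chi(g_t^{-1}bg_t)\) has the winding number
  \(w((a')^{-1},b,\chi)=0\).  So every character of~\(\hat A\) has
  winding number zero on the loop \(t\mapsto g_t\chi\).  By the
  structure of~\(\hat A\), this loop is null-homotopic.  Take
  \(x\in S\) with \(\bar x=\chi\).  The path \(t\mapsto p_t(x)\) lies
  in~\(S\) and lifts our null-homotopic loop.  So it is closed, that
  is, \(\chi(a)x=x\).  As~\(\chi\) is arbitrary, \(a=1\).
\end{proof}

From now on, \(G\) is any connected locally compact group and
\((A,R)\) is a nondegenerate alternating skew pair for~\(G\).  By the
Gleason--Yamabe Theorem \cite[Section~4.6]{Montgomery-Zippin}, there
are compact normal subgroups \(K_1\supseteq K_2\supseteq\dotsb\) such
that the quotients \(G_n=G/K_n\) are Lie groups and each neighbourhood
of~\(1\) contains some~\(K_n\).  The image~\(A_n\) of~\(A\) in~\(G_n\)
is a closed abelian normal subgroup.  Its dual~\(\hat A_n\) is the
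annihilator of the compact group \(A\cap K_n\).  So it is an open,
\(G\)-invariant subgroup of~\(\hat A\).  These subgroups increase
with~\(n\).  They exhaust~\(\hat A\) because~\(\T\) has no small
subgroups.  The restriction of~\(R\) to~\(\hat A_n\) gives an
alternating skew pair for~\(G_n\), which may be degenerate.
Let~\(w_n\) be the winding number function for \(A_n\subseteq G_n\).

\begin{lemma}
  \label{lem:vanishing}
  The function~\(w_n\) vanishes for all~\(n\).
\end{lemma}

\begin{proof}
  For \(a,b\in A\) and \(\chi\in\hat A_n\), let \(w(a,b,\chi)\) be the
  value of~\(w_n\) on~\(\chi\) and the images of \(a\) and~\(b\).
  This does not depend on~\(n\) because a path in~\(G_{n+1}\) projects
  to one in~\(G_n\).  So we get a function on
  \(A\times A\times\hat A\) with the properties in
  Lemma~\ref{lem:winding}.

  Let~\(r\) be as in~\eqref{eq:r}.  For \(\chi,\xi\in\hat A\) and
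  \(g\in G\), the invariance of~\(R\) gives
  \[
    \chi(g\,r(\xi)\,g^{-1})
    =R(g^{-1}\chi,\xi)
    =R(g\xi,\chi)^{-1}
    =\xi(g^{-1}r(\chi)\,g)^{-1}.
  \]
  Choose~\(n\) with \(\chi,\xi\in\hat A_n\).  Then all terms depend
  only on the image of~\(g\) in~\(G_n\).  Let this image run through a
  path from~\(1\) to the image of \(a\in A\), and compare winding
  numbers.  We find
  \[
    w(a,r(\xi),\chi)=-w(a^{-1},r(\chi),\xi)=w(a,r(\chi),\xi).
  \]
  So the function
  \(h(\chi_1,\chi_2,\chi_3)=w(r(\chi_1),r(\chi_2),\chi_3)\) is
  symmetric in the last two variables.  It is antisymmetric in the
  first two by Lemma~\ref{lem:winding}.  Hence it changes sign under a
  cyclic permutation of the variables.  That permutation has
  order~\(3\), and so \(h=0\).  (The same parity argument shows that a
  Lie algebra with an invariant symplectic form is abelian, see
  \cite[Section~2]{EG:Invariant}.)  Since~\(r\) has dense range
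  and~\(w\) is continuous in its first two variables, \(w=0\).
\end{proof}

Fix~\(\iota\) on~\(E\), and let \(E_n\subseteq E\) be the preimage
of~\(\hat A_n\).  This is an open, \(\iota\)-invariant subgroup and a
Heisenberg extension for the restriction of~\(R\).  By Lemmas
\ref{lem:Lie} and~\ref{lem:vanishing}, the group \(G_n/A_n\) has an
even lift to~\(E_n\).  As \(G_n/A_n\) is a quotient of~\(Q\), we get a
continuous action of~\(Q\) on~\(E_n\) that commutes with~\(\iota\).
These actions are compatible for different~\(n\) by the uniqueness of
even lifts.  The open subgroups~\(E_n\) cover~\(E\).  So the actions
combine to an even lift of~\(Q\) to~\(E\).  Thus~\(P\) splits, and
Theorem~\ref{the:connected} is proved.

\end{document}
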